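\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HT}{{\mathcal{HT}}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\simq}{\sim_{\QQ}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\Cov}{\operatorname{Cov}}
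\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{How many log canonical thresholds are there?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $f$ be a holomorphic function vanishing at $0\in\CC^n$. Its {\it log
canonical threshold} $c_0(f)$ is the supremum of those $s$ for which
$|f|^{-s}$ is square integrable near $0$. It is a rational number in $[0,1]$.
Every such number occurs for some $n$, but few occur when $n$ is fixed. This
paper is about the following problem.

\begin{ques}
How many of the fractions with denominator at most $Q$ are log canonical
thresholds in dimension $n$? How densely do they gather around a given
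accumulation point?
\end{ques}

The location of the accumulation points is known. Building on the work of
de~Fernex and Musta\c{t}\u{a} \cite{dfm}, Koll\'ar \cite[Thm.7]{kol08} proved
that they are the thresholds in dimension $n-1$, with the possible exception
of $1$. The value $1$ was excluded by de~Fernex, Ein and Musta\c{t}\u{a}
\cite{dfem}, and Hacon, M\textsuperscript{c}Kernan and Xu \cite{hmx} extended
the theorem to singular varieties. Liu, Meng and Xie \cite{lmx} then described
the thresholds near those accumulation points that are not limits of other
accumulation points.

We measure the set of thresholds near every accumulation point, on smooth and
on singular varieties. In particular, the answer to the first question is
$$
Q^{\,2-3^{1-n}+o(1)}.
$$
Sections \ref{low.sec} and \ref{count.sec} are elementary. The remaining
sections use the minimal model program (MMP), with the terminology of
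\cite{km}.

\section{Main results}

\begin{defn}
As in \cite{kol08}, let $\HT_n$ be the set of all $c_0(f)$ in $n$ variables,
including $c_0(0)=0$. Let $\TT_n$ consist of $0$ and the numbers
$$
\lct(X,\Delta;D)=\sup\{t: (X,\Delta+tD)\mbox{ is lc}\},
$$
where $(X,\Delta)$ is an $n$-dimensional lc pair over $\CC$, $\Delta$ is
reduced or zero, and $D\neq0$ is an effective $\QQ$-Cartier Weil divisor. Thus
$\HT_n\subset\TT_n$. We write $\cS_n$ for either of these two sequences of
sets, with $\cS_0=\{0\}$ and $\cS_{-1}=\emptyset$.

By \cite{kol08, dfem, hmx}, the set $\cS_n\subset\QQ\cap[0,1]$ is closed,
contains $\cS_{n-1}$ and satisfies the ascending chain condition (ACC). Its set
of accumulation points is $\cS_{n-1}\setminus\{1\}$.
\end{defn}

\begin{defn}
Let $\den c$ denote the denominator of $c\in\QQ$. For
$\cZ\subset\QQ\cap[0,1]$, let $\Num(\cZ,Q)$ be the number of $c\in\cZ$ with
$\den c\leq Q$. Let $\Cov(\cZ,\eta)$ be the least number of half open intervals
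of length $\eta$ that cover $\cZ$. Clearly $\Num(\cZ,Q)\leq\Cov(\cZ,Q^{-2})$.
The {\it Minkowski dimension} of $\cZ$ is
$\lim_{\eta\to0}\log\Cov(\cZ,\eta)/\log(1/\eta)$, when the limit exists.
\end{defn}

Our main theorem is a quantitative form of the accumulation theorem.

\begin{thm}\label{main.thm}
Let $\gamma$ be an accumulation point of $\cS_n$. Define $k<n$ by
$\gamma\in\cS_k\setminus\cS_{k-1}$ and set $s=n-k$. Let $\cZ=\cS_n\cap U$,
where $U$ is a sufficiently small neighborhood of $\gamma$. Then, as
$Q\to\infty$,
$$
\frac{Q^{\,2-3^{1-s}}}{(\log Q)^{2^s-2}}\ \ll\ \Num(\cZ,Q)\ \leq\
\Cov(\cZ,Q^{-2})\ \ll\ Q^{\,2-3^{1-s}}.
$$
In particular, $\cZ$ has Minkowski dimension
$$
1-\frac1{2\cdot 3^{s-1}}.
$$
The same statements hold for the whole set $\cZ=\cS_n$, with $s=n$.
\end{thm}

Thus $\HT_1,\HT_2,\HT_3,\dots$ have dimensions
$\frac12,\frac56,\frac{17}{18},\dots$, and allowing singular varieties does not
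increase them. Moreover, the local dimension of $\HT_n$ at an accumulation
point $\gamma$ determines how many variables are needed to realize $\gamma$.

The upper bound comes from the following property of a single threshold.

\begin{thm}\label{approx.thm}
For every $n$ there is a $K$ with the following property. If
$0\neq c\in\TT_n$, then there are $d\leq n$, real numbers
$1/K\leq t_1\leq\dots\leq t_d$ and rational numbers
$0=c_0,c_1,\dots,c_d=c$ in $[0,c]$ such that
$$
c-c_{j-1}\leq K/t_{j}\qtq{and}\den c_j\leq K\,t_1\cdots t_j
\qtq{for $1\leq j\leq d$.}
$$
\end{thm}

The model case is $z_1^{t_1}+\dots+z_n^{t_n}$, where
$c_j=\frac1{t_1}+\dots+\frac1{t_j}$. There these inequalities are the usual
starting point for the study of sums of unit fractions; see \cite{sound}.

One may hope that the upper bound of (\ref{main.thm}) is the true order of
$\Num$. This holds for $s=1$, but in general some logarithmic loss is
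unavoidable.

\begin{prop}\label{log.prop}
$\Num(\HT_2,Q)\ll Q^{5/3}(\log Q)^{-\delta/3}$, where
$\delta=1-\frac{1+\log\log2}{\log2}=0.086\dots$.
\end{prop}

We do not determine the correct power of $\log Q$ for $s\geq2$. Our constants
are not explicit, so they say nothing about the optimal gap below $1$
conjectured in \cite{kol08}.

\begin{say}[Earlier special cases]
By \cite{lmx}, if $s=1$ and $\cS_n=\TT_n$, then the points of
$\cZ\setminus\{\gamma\}$ lie in finitely many sequences $\gamma+b/m$,
$m=1,2,\dots$. This gives the upper bound of (\ref{main.thm}) in that case.
Chen, Jiang and Wu \cite{cjw} show that the sums of $n$ unit fractions form a
set of Minkowski dimension $1-2^{-n}$. So for $n\geq2$ the thresholds of the
polynomials $\sum z_i^{t_i}$ form a subset of $\HT_n$ of strictly smaller
dimension. The covering argument in Section \ref{count.sec} is similar to
theirs.
\end{say}

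\begin{say}[Results of Hacon, M\textsuperscript{c}Kernan and Xu]\label{hmx.say}
Besides the ACC and the closedness of $\cS_n$, we use the following.
\begin{enumerate}
\item \cite[1.3]{hmx} Let $(W,\Gamma)$ be a projective lc pair with $K_W+\Gamma$
big, all of whose coefficients are $1$ or of the form $1-\frac1m$. Then
$\vol(K_W+\Gamma)\geq v$ and $|\lfloor r(K_W+\Gamma)\rfloor|$ is birational,
where $v>0$ and $r$ depend only on $\dim W$.
\item \cite[11.4--5]{hmx} Let $d\geq1$ and $0<c\leq1$. Then $c\in\TT_{d+1}$ iff
there is a projective lc pair $(W,\Gamma)$ with $1\leq\dim W\leq d$ and
$K_W+\Gamma\equiv0$, whose coefficients are $1$ or of the form $(m-1+kc)/m$.
Here $m\geq1$ and $k\geq0$ are integers, and $k>0$ at least once. If $c<1$, one
can choose the pair klt, with $W$ $\QQ$-factorial of Picard number $1$.
\end{enumerate}
\end{say}

\section{Constructing thresholds}\label{low.sec}

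\begin{say}[Monomial thresholds]\label{mono.say}
Set $\one=(1,\dots,1)^T$. Call a square matrix $M$ of nonnegative integers
{\it admissible} if it is invertible and the vectors $w=M^{-1}\one$ and
$\beta=(M^T)^{-1}\one$ have positive entries. Set
$$
c(M)=\textstyle\sum_i w_i=\sum_i\beta_i\qtq{and}\Delta(M)=|\det M|.
$$
The numbers $c(M),w_i,\beta_i$ are integer multiples of $1/\Delta(M)$.

Let $\mathfrak a_M$ be the ideal generated by the monomials whose exponents are
the rows of $M$. By \cite{how}, its log canonical threshold is $c(M)$. Indeed,
the weight $w$ gives the upper bound, and $M^T\beta=\one$ gives the lower
bound.

More generally, let $f$ be a function with threshold $\gamma$ on a klt variety
$C$, and let $M$ have size $s$. Then the ideal $(f)+\mathfrak a_M$ on
$C\times\CC^s$ has threshold $\gamma+c(M)$. This is the same monomial
computation, done on a log resolution of $f$. If $\gamma+c(M)<1$, then a
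general linear combination of the generators has the same threshold, by
Bertini's theorem; cf.\ \cite[9.2.28]{laz}.
\end{say}

\begin{lem}\label{border.lem}
Let $M$ be admissible of size $j$. Set $c=c(M)$, $q=\den c$ and
$\Delta=\Delta(M)$. For all integers $1\leq a,b\leq q$ there is a
$\rho\in\frac1{j\Delta}\ZZ$ with the following property. For every
$y\in\rho+\ZZ$ with $y>\Delta$, there is an admissible $M'$ of size $j+1$ such
that
$$
c(M')=\frac cj+\frac{ab}{j^2q^2y}\qtq{and}\Delta(M')=j^j\Delta y.
$$
\end{lem}

Proof. Some integer multiple $v$ of $\one$ satisfies $v\cdot w\equiv-b/q$ modulo
$\ZZ$. Write $v=M^T\lambda$, so that $v\cdot w=\sum\lambda_i$. We may change the
$\lambda_i$ by integers. First move them into $[0,1)$, then increase
$\lambda_1$ until $\sum\lambda_i=j-b/q$. Now $v$ is a nonnegative integer
vector. In the same way we find a nonnegative integer vector $u=M\mu$ with
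$\mu_i\geq0$ and $\sum\mu_i=j-a/q$. Set
$$
\rho=-\frac{v\cdot\mu}{j}=-\frac{\lambda\cdot u}{j}\qtq{and}
M'=\begin{pmatrix} jM& u\\ v^T& y-\rho\end{pmatrix}.
$$
Then $\det M'=j^jy\det M$, and the solution of $M'w'=\one$ is
$$
w'=\bigl((w-z\mu)/j,\ z\bigr)\qtq{where} z=b/(jqy).
$$
It is positive since $z\mu_i<1/y<1/\Delta\leq w_i$. The same argument applies
to the transpose. Summing the entries of $w'$ gives $c(M')$.\qed

\begin{prop}\label{low.prop}
Fix $j\geq1$. For large $X$ set $Q_j=X^{3^{j-1}}$ and
$\Lambda_j=(\log X)^{2^j-2}$. There is a set $\cG_j$ of
$\gg Q_j^2/(X\Lambda_j)$ distinct numbers $c(M)\ll1/X$, where $M$ is admissible
of size $j$ and $\Delta(M)\ll Q_j$.
\end{prop}

Proof. For $j=1$ take $M=(a)$ with $X\leq a\leq2X$.

Assume that we have $\cG_j$. Only $O(z^2/X)$ positive fractions of size $O(1/X)$
have denominator $\leq z$. After discarding at most half of $\cG_j$, we may thus
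assume that all its denominators are $\gg Q_j\Lambda_j^{-1/2}$. Choose an
integer $Y\asymp Q_j^2$ that exceeds all the $\Delta(M)^2$.

For $c=c(M)\in\cG_j$ apply (\ref{border.lem}), where $5\leq a<b\leq q$ are
primes not dividing $j\Delta$, and $Y<y\leq2Y$. There are
$\gg Q_j^2/(\Lambda_j\log^2X)$ such pairs $(a,b)$. For each pair, the integers
$j\Delta y$ form a progression with difference $j\Delta$, so at least half of
them are prime to $ab$. Keep only these. Then $ab/(j\Delta y)$ is in lowest
terms, so different triples $(a,b,y)$ give different values $c(M')$.

These values lie in $\bigl(\frac cj,\frac cj+\frac1{jY}\bigr)$. Two elements of
$\cG_j$ differ by at least $1/Y$, so these intervals are disjoint. We obtain
$$
\gg\frac{Q_j^2}{X\Lambda_j}\cdot\frac{Q_j^2}{\Lambda_j\log^2X}\cdot Q_j^2
=\frac{Q_{j+1}^2}{X\Lambda_{j+1}}
$$
values, with $c(M')\ll1/X$ and $\Delta(M')\ll Q_j^3=Q_{j+1}$.\qed

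\begin{say}[Proof of (\ref{log.prop})]
The set $\HT_1$ contributes $O(Q)$. Let $c=p/q\in\HT_2\setminus\HT_1$ be in
lowest terms. By Varchenko's theorem (see \cite[Sec.2]{kol08}), the point
$(1/c,1/c)$ is interior to an edge of a Newton polygon. Let the end points be
$(a,b)$ and $(b',a')$, where we may assume that $b,b'<a\leq a'$. Then
$c\leq2/a$, the number $q$ divides $\Delta=aa'-bb'$, and
$$
pa-q=(a-b)(a-b')\,q/\Delta .
$$
Hence $pa-q$ divides $(a-b)(a-b')$, so it is a product of two integers in
$[1,a]$. By \cite{ford} there are $\ll a^2(\log 2a)^{-\delta}$ such products.
Each of them determines $q$ modulo $a$.

For $A\leq Q$, the values $a\leq A$ thus give $\ll QA^2(\log A)^{-\delta}$
fractions with $q\leq Q$. The values $a>A$ give $\ll Q^2/A$ fractions, since
then $c<2/A$. Take $A=Q^{1/3}(\log Q)^{\delta/3}$.\qed
\end{say}

\section{Counting well approximable numbers}\label{count.sec}

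\begin{lem}\label{count.lem}
Fix $s\geq1$ and $K$. Let $\cZ$ be the set of those $c$ for which there are
rational numbers $c_0,\dots,c_s=c$ in $[0,1]$ and real numbers
$0<t_1\leq\dots\leq t_s$ such that $\den c_0\leq K$ and
$$
|c-c_{j-1}|\leq K/t_j,\qquad\den c_j\leq Kt_1\cdots t_j
\qtq{for $1\leq j\leq s$.}
$$
Then $\Cov(\cZ,Q^{-2})\ll Q^{2-3^{1-s}}$.
\end{lem}

Proof. Set $X=Q^{3^{1-s}}$, $Q_0=1$ and $Q_j=X^{3^{j-1}}$ for $j\geq1$. Thus
$Q_s=Q$. Let $A_j$ be the set of all $c_j$ that occur in some system as above
with $t_1\cdots t_i\leq Q_i$ for every $i\leq j$. Then $|A_0|\ll1$.

Let $c_j\in A_j$ have denominator $q$. Then $q\leq KQ_j$ and
$q\leq KQ_{j-1}t_j$. Hence
$$
|c_j-c_{j-1}|\leq 2K/t_j\leq2K^2Q_{j-1}/q .
$$
Given $c_{j-1}\in A_{j-1}$ and $q$, this leaves $O(Q_{j-1})$ numerators. So
$|A_j|\ll|A_{j-1}|Q_{j-1}Q_j$, and by induction
$$
|A_j|\ll Q_j^2/X\qtq{for $j\geq1$.}
$$

If $c\in\cZ\setminus A_s$, let $j<s$ be the first index with
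$t_1\cdots t_{j+1}>Q_{j+1}$. Then $t_{j+1}>Q_{j+1}/Q_j$, so $c$ is within
$KQ_j/Q_{j+1}$ of $A_j$. This distance is $K/X$ for $j=0$ and $K/Q_j^2$ for
$j\geq1$. Each of these neighborhoods of the $A_j$, as well as $A_s$ itself, is
covered by $O(Q^2/X)$ intervals of length $Q^{-2}$.\qed

\section{Cones}\label{cone.sec}

We replace a threshold by a graded ring, which can be studied by projective
methods.

\begin{defn}
A {\it cone} of dimension $d$ with threshold $c$ is a triple $(R,f,\omega)$ as
follows.
\begin{enumerate}
\item $R=\bigoplus_{t\geq0}R_t$ is a normal, finitely generated, graded domain
of dimension $d$ with $R_0=\CC$. Its degrees generate $\frac1q\ZZ$ for some
integer $q$, and $0\neq f\in R_1$.
\item $\omega$ is a homogeneous generator of the canonical module, of degree
$c$.
\item $C=\spec R$ is klt and $(C,c\ddiv f)$ is lc.
\end{enumerate}
The grading defines a divisor over $C$ with log discrepancy $qc$, along which
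$f$ has order $q$. Thus $0<c=\lct(C,0;\ddiv f)\in\TT_d$.

We say that the cone is {\it $T$-bounded} if $R$ contains $d$ algebraically
independent homogeneous elements $h_1,\dots,h_d$ of degree $\leq T$.
\end{defn}

\begin{say}[The projective closure]\label{closure.say}
Set $V=\proj R[\tau]$ with $\deg\tau=1/q$, and let $E=V\setminus C$ and $L=qE$.
Then $L$ is ample and $H^0(V,\lfloor tL\rfloor)=R_{\leq t}$. We denote all
pull-backs of $L$ again by $L$.

Let $g\in R$ be homogeneous of positive degree and set $Z=(g=1)\subset C$. The
map $(z,y)\mapsto y^{-1}\cdot z$ extends to a finite map from $Z\times\CC$ onto
an open subset of $V$, and these open sets cover $E$. The map is \'etale over
$C$, and $E$ pulls back to $(y=0)$. A homogeneous form of degree $e$ pulls back
to $y^{-qe}(\eta_1+\eta_2\wedge d\log y)$, where the $\eta_i$ are forms on $Z$.
By \cite{gkkp}, forms on the smooth locus of a klt variety extend to every
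resolution. We conclude the following.
\begin{enumerate}
\item $\ddiv\omega=-E-cL$ and $\ddiv f\geq-L$. The pair
$(V,-\ddiv\omega+c\ddiv f)$ is lc.
\item A homogeneous $p$-form of degree $e$ that is regular on $C_{\rm reg}$
gives a section of $\Omega^p(\log\supp L)(\lfloor eL\rfloor)$ on every log
resolution of $(V,E)$.
\end{enumerate}
\end{say}

\begin{prop}\label{cone.prop}
For every $n$ there is a $T$ such that the following hold.
\begin{enumerate}
\item Every $0\neq c\in\TT_n$ is the threshold of a $T$-bounded cone of
dimension $\leq n$.
\item Let $c\in\HT_d\setminus\HT_{d-1}$ with $1\leq d\leq n$. There are a
polynomial $f$ with $c_0(f)=c$ and a divisorial valuation $v$ centered at
$0\in\CC^d$, with $v(f)=1$ and log discrepancy $A(v)=c$, such that
$R=\gr_v\OO_{\CC^d,0}$ and the initial forms of $f$ and of
$dz_1\wedge\dots\wedge dz_d$ give a $T$-bounded cone.
\end{enumerate}
\end{prop}

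Proof of (1). If $c=1/m$, take $R=\CC[z]$ and $f=z^m$. Otherwise
(\ref{hmx.say}.2) gives a klt pair $(W,\Delta+cD)$ with $1\leq \dim W<n$, where
$$
\textstyle\Delta=\sum_P(1-\frac1{m_P})P\qtq{and}
D=\sum_P\frac{k_P}{m_P}P\ \mbox{ is ample.}
$$
Here $K_W+\Delta+cD\simq0$ since $W$ is a klt Fano variety. Choose a rational
top form $\theta$, a rational function $\phi$ and an integer $N$ such that
$Nc\in\ZZ$ and $\ddiv\theta+\Delta+cD=\frac1N\ddiv\phi$. Let $f$ be a variable
of degree $1$. Let $R$ be the normalization of
$\bigoplus_iH^0(W,\lfloor iD\rfloor)f^i$ in the field obtained by adjoining
$u=f^c\phi^{-1/N}$, and set $\omega=u\,\theta\wedge d\log f$.

The valuation of a divisor of $C$ lying over $P$ restricts to $m_P\ord_P$ on
$\CC(W)$. Along such a divisor, $f$ has order $k_P$ and $\omega$ has order $0$.
So $\omega$ is a generator, and outside the vertex $(C,c\ddiv f)$ is the crepant
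pull-back of $(W,\Delta+cD)$. Thus we have a cone. Moreover, the only lc places
of $(V,-\ddiv\omega+c\ddiv f)$ are $E$ and the divisor over the vertex given by
the grading.

On a log resolution $\tilde V$, and for $0<\epsilon\ll1$, all coefficients of
$$
B=-\ddiv\omega+(c-\epsilon)\ddiv f+2\epsilon\ddiv(f-1)
$$
are therefore $<1$. Let $\Theta$ be the reduced union of the supports of $L$,
$\ddiv\omega$, $\ddiv f$ and $\ddiv(f-1)$. Then
$K_{\tilde V}+\Theta\simq\Theta-B$ is big, since $\Theta-B$ is effective and its
support contains $\supp L$. By (\ref{hmx.say}.1), $|r(K_{\tilde V}+\Theta)|$ is
birational for a bounded $r$. Its sections have the form
$g\,\omega^r/(f^2-f)^r$ with $g\in R_{\leq2r}$. Hence the cone is $2r$-bounded.
\medskip

Proof of (2). We may assume that $d\geq2$. By \cite[Sec.5]{kol08}, $c=c_0(f)$
for a polynomial $f$. The origin is an isolated lc center of $(\CC^d,c\ddiv f)$,
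since otherwise a hyperplane section shows that $c\in\HT_{d-1}$. By tie breaking
and \cite{bchm}, some lc place $S$ is the exceptional divisor of a plt blow-up;
see the proof of \cite[Lem.1]{xu}. Set $q=\ord_Sf$ and $v=\frac1q\ord_S$.

Then $\spec R$ is the orbifold cone over $(S,{\rm Diff}_S\,0)$ polarized by
$-S|_S$; see \cite[Sec.2]{lx}. This pair is klt. Adding $c$ times the
restriction of the birational transform of $\ddiv f$ gives an lc pair with
trivial log canonical class. So we have a cone with threshold $c$.

It remains to bound $T$. Since $\sum_i v(z_i)\leq A(v)\leq1$, we can take for
$h_1$ the initial form of a coordinate. Assume that $h_1,\dots,h_r\in R$ are
algebraically independent and homogeneous of positive degree $\leq T_r$, where
$r<d$. Lift them to $\tilde h_i\in\OO_{\CC^d,0}$.

Let $\Omega$ be the module of logarithmic $1$-forms at the generic point of $S$.
Its exterior powers define the value $v$ of any form. The $d\log\tilde h_i$ are
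part of a basis of $\Omega$, and the $dz_i$ generate a submodule of colength
$qc$. So for some $a$ the form
$$
\tilde\eta=dz_a\wedge d\tilde h_1\wedge\dots\wedge d\tilde h_r
\qtq{has value} e\leq c+rT_r.
$$
Its initial form $\eta$ is regular on $C_{\rm reg}$, as one sees on the
degeneration of $\CC^d$ to $C$ given by the extended Rees algebra of $v$.

We claim that $\eta=d\sigma\wedge dh_1\wedge\dots\wedge dh_r$ for a rational
function $\sigma$ on $C$. Write the completion of $\CC(z)$ at $v$ as
$\kappa((\pi))$, where $\kappa$ contains the Laurent monomials in the
$\tilde h_i$ of value $0$. By Hensel's lemma we can choose $\pi$ such that a
Laurent monomial of least positive value has the form $u\pi^m$ with
$u\in\kappa$. Then every $\tilde h_i$ has this form. Identify $\CC(C)$ with
$\kappa(\pi)$ and expand $z_a=\sum_m u_m\pi^m$. We can take for $\sigma$ the
first term that contributes to $\tilde\eta$.

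Let $\tilde V$ be a log resolution on which $(1:h_1:\dots:h_r)$ is a morphism
to $\PP^r$. The pull-back $H$ of the hyperplane at infinity satisfies
$H\leq T_rL$. Let $G$ be a general fiber and set
$\omega_G=\omega/(dh_1\wedge\dots\wedge dh_r)$. By (\ref{closure.say}.2),
applied to $\eta$, the form $d\sigma|_G$ is a section of
$\Omega^1_G(\log\supp L)(\lfloor eL\rfloor)$. Hence $\sigma|_G$ is a nonconstant
function whose poles are bounded by $eL$. Applying (\ref{closure.say}.2) also to
$\omega$, we get
$$
\sigma\omega_G\in H^0\bigl(G,K_G+\lceil tL\rceil\bigr)\qtq{for} t=c+e+1.
$$

By Kawamata--Viehweg vanishing, $K_{\tilde V}+\lceil tL\rceil+iH$ has no higher
cohomology for $i\geq0$. The Koszul complex of $G$ now shows that
$\sigma\omega_G$ lifts to a section of $K_{\tilde V}+\lceil tL\rceil+rH$. This
section is $g\omega$, where $g\in R_{\leq t+rT_r}$ and $g|_G=\sigma|_G$. An
element of $R$ that is algebraic over $\CC(h_1,\dots,h_r)$ is locally constant
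on $G$. So some homogeneous component of $g$ can serve as $h_{r+1}$, with
$T_{r+1}=3+2rT_r$.\qed

\section{Subvarieties and denominators}\label{den.sec}

In this section and the next, we fix a $T$-bounded cone of dimension $d$ with
threshold $c$. Implied constants depend only on $d$ and $T$.

\begin{defn}
Let $F\subset V$ be a subvariety of dimension $j\geq1$ that is not contained in
$E$. Let $F^\nu$ be its normalization and $\Sigma\subset F^\nu$ the reduced
preimage of $E$. Set
$$
\deg F=L^j\cdot F\qtq{and}
\alpha(F)=-\frac{(K_{F^\nu}+\Sigma)\cdot L^{j-1}}{\deg F}.
$$
By (\ref{closure.say}.1), $\alpha(V)=c$.
\end{defn}

The next result is the source of the approximations in (\ref{approx.thm}). It is
essential that the bound is linear in $\deg F$.

\begin{prop}\label{den.prop}
Let $F$ be a general member of a family of $j$-dimensional subvarieties that
covers $V$, where $1\leq j\leq d$. Then there is a rational number $c'\geq0$
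such that
$$
\alpha(F)\leq c'\leq c\qtq{and}\den c'\ll\max\{1,\deg F\}.
$$
\end{prop}

Proof. If $\alpha(F)\leq0$, take $c'=0$. So assume that $\alpha(F)>0$.
\smallskip

{\it Step 1: definition of $c'$.} Cut down the base of the family and resolve.
We get a smooth projective variety $\mathcal Y$, generically finite over $V$,
with a fibration whose general fiber $Y$ is a resolution of $F^\nu$. We may
assume that $(1:h_1:\dots:h_d)$ is a morphism on $\mathcal Y$ and that all
divisors below have simple normal crossings. Dividing the pull-back of $\omega$
by a local volume form on the base gives a rational $j$-form $\omega_Y$ on $Y$.

For a prime divisor $P\subset Y$ set
$$
a(P)=-1-\ord_P\omega_Y\qtq{and} b(P)=-\ord_Pf.
$$
Sub-lc pairs stay sub-lc under generically finite pull-back and under
restriction to a general fiber. So (\ref{closure.say}) gives
$$
a(P)\leq c\,b(P),\qquad b(P)\leq\ord_PL,\qquad
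a(P)<0\ \mbox{ if }\ \ord_PL=0.
\eqno{(\ref{den.prop}.1)}
$$
On $F^\nu$ we can thus write $\ddiv\omega_Y+\Sigma=Z-\sum_{P\subset\Sigma}a(P)P$,
where $Z\geq0$. Intersecting with $L^{j-1}$ gives
$$
\textstyle\sum_{P\subset\Sigma}a(P)\,(P\cdot L^{j-1})
=\alpha(F)\deg F+Z\cdot L^{j-1}.
\eqno{(\ref{den.prop}.2)}
$$
In particular, some $P$ has $a(P)>0$, and hence $b(P)>0$. Define
$$
c'=\max\{a(P)/b(P):\ P\subset Y,\ b(P)>0\}.
$$
Then $0<c'\leq c$, and $a(P)\leq c'b(P)\leq c'\ord_PL$ for every $P$. By
(\ref{den.prop}.2) we get $\alpha(F)\leq c'$ and $Z\cdot L^{j-1}\leq\deg F$.
Note that
$$
B=-\ddiv\omega_Y+c'\ddiv f
$$
has all coefficients $\leq1$, with equality along some pole of $f$.
\smallskip

{\it Step 2: a pair of log general type.} Let $|H|$ be the base point free system
on $Y$ given by $1,h_1,\dots,h_d$. It is big, and $H\leq TL$. Let $\Theta$ be
the reduced union of the exceptional divisors of $Y\to F^\nu$, the supports of
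$L$, $\ddiv\omega_Y$ and $\ddiv f$, and $j+2$ general members of $|H|$.

A general projection to $\PP^j$ shows that $|K_Y+(j+1)H|\neq\emptyset$. So
$K_Y+\Theta$ is big. On $F^\nu$, the divisor $\Theta$ is bounded by the sum of
$\Sigma$, $Z$, the zero divisor of $f$ and the members of $|H|$. Since
$\alpha(F)>0$, it follows that
$$
(K_Y+\Theta)\cdot L^{j-1}\leq\bigl(2+(j+2)T\bigr)\deg F.
\eqno{(\ref{den.prop}.3)}
$$

{\it Step 3: choice of a divisor computing $c'$.} The divisor $M=\Theta-B$ is
effective, and $M\simq K_Y+\Theta$. Let $\Lambda=\sum b(P)P$, summed over those
$P$ with $b(P)>0$ and $a(P)=c'b(P)$. These are exactly the poles of $f$ that do
not appear in $M$. For $0<\epsilon\ll1$, the divisor
$M+\epsilon\Lambda+\epsilon\ddiv f$ is therefore effective and has no component
in common with $\Lambda$.

By \cite[Thm.A]{fkl}, subtracting an effective divisor from a big divisor lowers
the volume, unless it is contained in the negative part $N_\sigma$. Hence
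$\vol(M+\epsilon\Lambda)>\vol(M)$. Since $\vol^{1/j}$ is concave on the big
cone, the derivative of $\vol$ at $M$ in the direction $\Lambda$ is positive.

By \cite{bfj, elmnp}, the volume is differentiable on the big cone, and its
derivative at $M$ in the direction of a prime divisor contained in the augmented
base locus ${\mathbf B}_+(M)$ is zero. So some component $P$ of $\Lambda$ is not
contained in ${\mathbf B}_+(M)$. Since $c'=a(P)/b(P)$, it is enough to bound
$b(P)$.
\smallskip

{\it Step 4: the bound.} If $j=1$ then $b(P)\leq\deg F$, so let $j\geq2$. Choose
a general $0\leq A\simq2L$ with small coefficients. By (\ref{den.prop}.1), for
$0<\epsilon\ll1$ the divisor
$$
\Theta_\epsilon=(1-\epsilon)\Theta-\epsilon(\ddiv\omega_Y+2L)+A
$$
has coefficients in $[0,1)$. Moreover
$K_Y+\Theta_\epsilon\simq(1-\epsilon)(K_Y+\Theta+A)$ is big. By \cite{bchm}, an
MMP for $(Y,\Theta+A)$ thus ends with a $\QQ$-factorial dlt pair
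$(Y',\Theta'+A')$ such that $N=K_{Y'}+\Theta'+A'$ is nef.

By the choice of $P$, we can write $M$, up to $\simq$, as the sum of an ample
divisor and an effective divisor not containing $P$. So $P$ is not contracted,
and $K_{Y'}+\Theta'$ is big on its birational transform $P'$. By adjunction,
$(K_{Y'}+\Theta')|_{P'}=K_{P'}+\Gamma$, where $(P',\Gamma)$ is as in
(\ref{hmx.say}.1). Therefore
$$
N^{j-1}\cdot P'\geq\vol(K_{P'}+\Gamma)\gg1.
$$

Pull back to a common resolution of $Y$ and $Y'$. There $N\leq K_Y+\Theta+A$, so
$N\cdot L^{j-1}\ll L^j$ by (\ref{den.prop}.3). Both $N$ and $L$ are nef, so the
sequence $N^i\cdot L^{j-i}$ is log concave \cite[Sec.1.6]{laz}. Since
$b(P)P\leq L$, we conclude that
$$
b(P)\ll b(P)\,(N^{j-1}\cdot P')\leq N^{j-1}\cdot L\leq
\Bigl(\frac{N\cdot L^{j-1}}{L^j}\Bigr)^{j-1}L^j\ll\deg F.\qed
$$

To make use of (\ref{den.prop}) we need a lower bound for $\alpha(F)$.

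\begin{lem}\label{adj.lem}
Let $0\leq G\simq\eta L$, and let $F$ be a positive dimensional subvariety that
meets $C_{\rm reg}$. Assume that, near the generic point of $F$, the pair
$(V,G)$ is lc and $F$ is its only lc center. Then $\alpha(F)\geq c-\eta$.
\end{lem}

Proof. Kawamata's subadjunction \cite{kaw}, in the form
\cite[8.6.1, 8.7.1]{kol07}, says that for such a center
$(K_V+G)|_{F^\nu}-K_{F^\nu}$ is a limit of effective classes. To bring in
$\Sigma$, we apply this on a cover.

Choose $m$ with $mL$ very ample, and a general $h\in R_{\leq m}$. Write
$\ddiv h=H-mL$. For a large prime $p$, normalize $V$ in $\CC(V)(h^{1/p})$. This
cover is totally ramified along $E+H$ and \'etale elsewhere. The induced cover
of $F^\nu$ is irreducible and totally ramified along $\Sigma+H|_{F^\nu}$. Set
$j=\dim F$. Subadjunction on the cover and the Hurwitz formula give
$$
\bigl(K_{F^\nu}+(1-\tfrac1p)(\Sigma+H)\bigr)\cdot L^{j-1}\leq
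\bigl(K_V+(1-\tfrac1p)(E+H)+G\bigr)\cdot L^{j-1}\cdot F.
$$
Cancel $H$, let $p\to\infty$ and use $K_V+E\simq-cL$.\qed

\section{Successive minima}

The subvarieties we need are provided by the successive minima of Ambro and Ito
\cite{ai}, which we list in increasing order.

\begin{say}\label{min.say}
Let $x\in V$ be a very general point. Let $\cD(t)$ be the set of effective
$\QQ$-divisors $G\simq L$ with $\mult_xG>t$, and let $B(t)$ be the intersection
of their supports. The numbers
$$
t_j=\inf\{t\geq0:\dim_xB(t)\geq j\}\qquad(1\leq j\leq d)
$$
do not depend on $x$. The divisors $(h_i=h_i(x))$ show that
$1/T\leq t_1\leq\dots\leq t_d$. We use three facts.
\begin{enumerate}
\item $\deg V\leq d!\,t_1\cdots t_d$.
\item Let $t$ be rational and $F\ni x$ an irreducible component of $B(t)$. Then
$\mult_FG\geq\mult_xG-t$ for every effective $G\simq L$.
\item Let $x\in F\subset Z$ be subvarieties of dimensions $j<e$. Assume that for
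each $j<i\leq e$ there is a $t'_i<t_i$ such that all members of $\cD(t_i')$ have
multiplicity $\geq\mu_i>0$ along $F$. Then
$\deg Z\geq\mu_{j+1}\cdots\mu_e\deg F$. In particular, taking $F=\{x\}$, we get
$\deg Z\geq t_1\cdots t_e$.
\end{enumerate}
The first is the analog of Minkowski's second theorem proved in \cite{ai}. The
second is the differentiation lemma of Ein, K\"uchle, Lazarsfeld and Nakamaye
\cite{ekl, nak}; see \cite[Sec.3]{ai}. For the third, intersect $Z$ successively
with general members of $\cD(t'_e),\dots,\cD(t'_{j+1})$, each time keeping only
the components that contain $F$. These intersections are proper since
$\dim_xB(t_i')<i$. At each step the degree does not increase, while the
multiplicity along $F$ is multiplied by at least $\mu_i$.
\end{say}

\begin{lem}\label{gap.lem}
We have $c\leq4d/t_1$. If $1\leq j<d$ and $t_{j+1}\geq4t_j$, then $V$ is covered
by a family of $j$-dimensional subvarieties whose general member $F$ satisfies
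$$
\deg F\leq4^dd!\,t_1\cdots t_j\qtq{and}\alpha(F)\geq c-4d/t_{j+1}.
$$
\end{lem}

Proof. Choose a rational $t\in(t_j,2t_j)$ and a $j$-dimensional component
$F\ni x$ of $B(t)$. By (\ref{min.say}.2), for $i>j$ the members of
$\cD(\frac34t_i)$ have multiplicity $\geq\frac14t_i$ along $F$. The bound on
$\deg F$ follows from (\ref{min.say}.3) with $Z=V$ and from (\ref{min.say}.1).

For sufficiently divisible $m$, consider the members of $|mL|$ with multiplicity
$>\frac34mt_{j+1}$ at $x$. Their base locus is $B(\frac34t_{j+1})$, and $F$ is
one of its components. At the generic point of $F$, their base ideal has log
canonical threshold $\lambda\leq4d/(mt_{j+1})$. Let $G$ be $\lambda$ times the
average of many general members. Then (\ref{adj.lem}) applies with
$\eta=m\lambda$, and gives the bound on $\alpha(F)$.

Such an $F$ passes through every very general point. The Hilbert scheme has
countably many components, and $\deg$ and $\alpha$ are constructible in
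families. This gives the required family.

The same construction with $j=0$ and $F=\{x\}$ gives a $G\simq\eta L$ with
$\eta\leq4d/t_1$, such that $x$ is an isolated point of the non-klt locus of
$(V,E+G)$. If $\eta<c$, then $-(K_V+E+G)$ is ample, and this locus is connected
by Nadel vanishing. It contains $E$, a contradiction.\qed

\begin{say}[Proof of (\ref{approx.thm})]\label{approx.pf}
By (\ref{cone.prop}.1), $c$ is the threshold of a $T$-bounded cone. We show that
the theorem holds with the successive minima $t_j$ of {\it any} such cone.

Set $c_0=0$ and $c_d=c$. We have $c\ll1/t_1$ by (\ref{gap.lem}). By
(\ref{den.prop}) with $F=V$ and by (\ref{min.say}.1), $\den c\ll t_1\cdots t_d$.

Let $0<j<d$. If $t_{j+1}\geq4t_j$, let $c_j$ be the number $c'$ that
(\ref{den.prop}) attaches to the family of (\ref{gap.lem}). Otherwise set
$c_j=c_{j-1}$. In both cases $c-c_j\ll1/t_{j+1}$ and
$\den c_j\ll t_1\cdots t_j$, by induction and since $t_i\geq1/T$.\qed
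\end{say}

\section{Limits of thresholds}

To get the local form of (\ref{main.thm}), we show that near $\gamma$ the first
$k$ minima stay bounded.

\begin{prop}\label{limit.prop}
Consider a sequence of $T$-bounded cones of dimension $d$ whose thresholds
converge to $\gamma$, and let $1\leq k\leq d$. Assume that either
\begin{enumerate}
\item the cones arise from polynomials as in (\ref{cone.prop}.2) and
$\gamma\notin\HT_{k-1}$, or
\item $\gamma\notin\TT_{k-1}$.
\end{enumerate}
Then the minima $t_k$ of these cones are bounded.
\end{prop}

In both cases $\gamma>0$. We assume, for a contradiction and after passing to a
subsequence, that $t_k\to\infty$.
\medskip

Proof of (1). Let $f_i$ be the polynomials. We use their generic limit
\cite{dfm}, \cite[Sec.4]{kol08}. This is a power series $\hat f$ over an
algebraically closed extension of $\CC$, with $c_0(\hat f)=\gamma$. Every
constructible condition, defined over $\CC$, that holds for a truncation of
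$\hat f$ holds for the same truncation of infinitely many $f_i$. We write $J$
for multiplier ideals (see \cite{dfm} for the formal case) and $\fm$ for the
maximal ideal.

Every lc center of $\gamma\cdot\ddiv\hat f$ has codimension $\geq k$. Otherwise,
localizing and completing at its generic point would give
$\gamma\in\HT_{k-1}$. So if $\gamma'$ is slightly larger than $\gamma$, the zero
set of $J(\hat f^{\gamma'})$ has codimension $\geq k$. Hence there are linear
forms $\ell=(\ell_1,\dots,\ell_{d-k})$ over $\CC$ and an integer $M$ such that
$$
\fm^M\subset J(\hat f^{\gamma'})+(\ell).
$$
This stays true if we replace $\hat f$ by the ideal $(\hat f)+\fm^N$, and then
it is a constructible condition on a truncation. So for each $N$ it holds for
infinitely many of the ideals $(f_i)+\fm^N$.

Fix $\gamma<\gamma''<\gamma'$. By the summation formula \cite{mus},
$$
J\bigl(((f_i)+\fm^N)^{\gamma'}\bigr)\subset
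J(f_i^{\gamma''})+J\bigl(\fm^{N(\gamma'-\gamma'')}\bigr).
$$
Choose $N$ so large that the last term lies in $\fm^{M+1}$. Set
$\kappa=(\gamma''-\gamma)/2$. By Nakayama's lemma and the definition of $J$, for
infinitely many $i$ the ideal $\fb=J(f_i^{\gamma''})$ and the valuation $v$ of
the $i$th cone satisfy
$$
\fm^M\subset\fb+(\ell)\qtq{and} v(\fb)>\gamma''-c_0(f_i)>\kappa.
$$

Fix such an $i$. For $r\geq1$, the $\CC[[\ell]]$-module $\CC[[z]]/\fb^r$ is
generated by $(Mr)^k$ elements. Take more than $(Mr)^k$ power series $g_a$ with
$v(g_a)\leq\kappa r$, and express them through these generators modulo $\fb^r$.
The coefficient vectors are linearly dependent. This gives
$\lambda_a\in\CC[[\ell]]$, not all zero, such that
$\sum\lambda_ag_a\in\sum\lambda_a\fb^r$. Thus
$$
\textstyle v(\sum\lambda_ag_a)>\min_av(\lambda_a)+\kappa r\geq
\min_av(\lambda_ag_a).
$$
So the initial forms of the $g_a$ are linearly dependent over the field
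$\mathbb K$ generated by the initial forms of the elements of $\CC[[\ell]]$.
That is,
$$
\dim_{\mathbb K}\bigl(\mathbb K\cdot R_{\leq\kappa r}\bigr)\leq(Mr)^k.
$$

The field $\mathbb K$ has transcendence degree $\leq d-k$. Let $F$ be a
component of a very general fiber of the rational map that it defines on $V$.
Then $\dim F\geq k$, and the image of $R_{\leq\kappa r}$ in $\CC(F)$ has
dimension $\leq(Mr)^k$ for all $r$. Hence $\dim F=k$ and
$\deg F\leq k!(M/\kappa)^k$. By (\ref{min.say}.3),
$$
T^{1-k}t_k\leq t_1\cdots t_k\leq k!(M/\kappa)^k,
$$
a contradiction.
\medskip

Proof of (2). We use the MMP as in \cite[Sec.11]{hmx}. By (\ref{gap.lem}), $t_1$
is bounded. After passing to a subsequence, there is a $1\leq j<k$ such that
$t_j$ is bounded and $t_{j+1}\to\infty$. The varieties $F$ of (\ref{gap.lem})
have bounded degree, and $\alpha(F)\to\gamma$. The numbers $c'$ of
(\ref{den.prop}) converge to $\gamma$ and have bounded denominators, so
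eventually $c'=\gamma$. We show that $\gamma\in\TT_j$, which is a contradiction.

By the ACC there is a rational $0<t<\gamma$ such that
$\TT_{d+1}\cap[t,\gamma)=\emptyset$. In particular, every integer $>1/\gamma$ is
$>1/t$. Take a cone in the sequence with $c'=\gamma$ and $\alpha(F)>t$, and let
$Y$ and $B$ be as in Step 1 of (\ref{den.prop}). Let $\Gamma_0$ be the sum of
the prime divisors on $Y$ that are exceptional over $F^\nu$, or lie in
$\supp L$, or along which $f$ has order $>1/\gamma$. Let $D$ be the rest of the
zero divisor of $f$, and set $\Gamma_u=\Gamma_0+uD$. Then $\Gamma_\gamma$ is a
boundary, $\Gamma_\gamma\geq B$, and
$$
(K_Y+\Gamma_t)\cdot L^{j-1}\leq\bigl(t-\alpha(F)\bigr)\deg F<0.
$$

By \cite{bchm}, a $(K_Y+\Gamma_t)$-MMP ends with a Mori fiber space. Let $W$ be
its general fiber, and keep the same notation for the divisors on $W$. The pair
$(W,\Gamma_t)$ is dlt, so $(W,\Gamma_\gamma)$ is lc by the choice of $t$. Now
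$-(K_W+\Gamma_t)$ is ample, while $K_W+\Gamma_\gamma\simq\Gamma_\gamma-B\geq0$.
As the relative Picard number is $1$, the divisor $D$ is ample on $W$, and
$K_W+\Gamma_u\equiv0$ for some $t<u\leq\gamma$. By (\ref{hmx.say}.2),
$u\in\TT_{\dim W+1}$. Hence $u=\gamma$, and we are done if $\dim W<j$.

If $\dim W=j$, then $W$ is birational to $Y$. On $W$ the effective divisor
$\Gamma_\gamma-B$ is numerically trivial, hence zero. So $(W,\Gamma_\gamma)$ is
crepant to $(Y,B)$, and it is not klt. There are three cases.
\begin{enumerate}
\item[$\bullet$] If $\Gamma_0=0$ on $W$, then $W$ is klt and
$\gamma=\lct(W,0;D)\in\TT_j$.
\item[$\bullet$] If $\Gamma_0\neq0$ and $j\geq2$, apply adjunction to a
component of $\Gamma_0$. It meets the ample divisor $D$, so $\gamma\in\TT_j$ by
(\ref{hmx.say}.2).
\item[$\bullet$] If $\Gamma_0\neq0$ and $j=1$, then $W=\PP^1$ and
$\gamma\deg D=1$, so $\gamma\in\TT_1$.\qed
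\end{enumerate}

\begin{say}[Proof of (\ref{main.thm})]
We start with the lower bound. Apply (\ref{low.prop}) with $j=s$, where $X$ is a
small constant times $Q^{3^{1-s}}$. If $k>0$, realize $\gamma$ by a function on
a germ of $\CC^k$ or, when $\cS_k=\TT_k$, on a cone of dimension $\leq k$. Since
$\gamma<1$, it follows from (\ref{mono.say}) that $\gamma+\cG_s\subset\cZ$ for
large $Q$. These numbers have denominator $\leq Q$, and there are
$\gg Q^{2-3^{1-s}}(\log Q)^{2-2^s}$ of them. The case $\gamma=0$ also gives the
lower bound for $\cS_n$.

The upper bound for $\cS_n$, and hence for $\gamma=0$, follows from
(\ref{approx.thm}) and (\ref{count.lem}).

Finally let $k\geq1$. For each nonzero $c\in\cS_n$ choose a cone, using
(\ref{cone.prop}.1) if $\cS_n=\TT_n$ and (\ref{cone.prop}.2) if $\cS_n=\HT_n$.
Since $\cS_{k-1}$ is closed, we can choose $U$ disjoint from it. Then the cones
with $c\in U$ have dimension $d\geq k$. By (\ref{limit.prop}), after shrinking
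$U$, their minima $t_k$ are bounded. So in (\ref{approx.pf}) the denominator of
$c_k$ is bounded.

The cones with $d=k$ therefore give only finitely many thresholds. For $d>k$,
apply (\ref{count.lem}) to $c_k,\dots,c_d$ and $t_{k+1},\dots,t_d$. Since
$d-k\leq s$, we obtain $\Cov(\cZ,Q^{-2})\ll Q^{2-3^{1-s}}$.\qed
\end{say}

\end{document}
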